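\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\rmax}{\widetilde{max}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Hodge theory on Hitchin spaces and the growth of cohomology classes}
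\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a weighted Hodge theory for complete K\"ahler metrics on affine varieties. It assumes bounds on a K\"ahler potential, and no model at infinity. We show that the growth of closed forms computes Deligne's weight filtration, and we determine the weighted harmonic forms in every degree and for every non-zero weight. A second theorem shows that growth computes the perverse filtration of a proper map. Hitchin's metric satisfies the hypotheses of both. This gives a Hodge theory on moduli spaces of Higgs bundles in every rank, and identifies the two sides of $P=W$ with one Riemannian invariant. As an application, $P=W$ holds for smooth $\CC^*$-invariant hyperk\"ahler subvarieties, and for smooth components of irreducible representations over projective manifolds of any dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
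\tableofcontents

\section{Introduction}

Hodge theory on a non-compact manifold usually starts from a model for the metric at infinity. One inverts the Laplacian on the model and transfers the estimates to the manifold. For hyperk\"ahler $4$-manifolds, see \cite{HHM} for the ALE, ALF and ALG geometries, and \cite{CVZ} for ALG$^*$. The ALG and ALG$^*$ spaces are the four-dimensional members of a much larger family, the moduli spaces of Higgs bundles \cite{CK,CaoM}. In higher dimensions, Hitchin's metric has a model over the regular part of the Hitchin base \cite{MSWW}. But the singular fibers run out to infinity, and no model is known along all of them. The purpose of this paper is to build a weighted Hodge theory which does not need one. We begin with the objects to be computed.

\begin{definition}[Growth and weighted harmonic forms]
Let $(M,g)$ be a Riemannian manifold with a smooth proper function $r>0$. For $c\in H^k(M)\equiv H^k(M;\RR)$, let
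\[
\cN(c,a)\equiv\inf\big\{\|\alpha\|_{L^2(\{r\le a\})}\ \big|\ \alpha\text{ is a closed form representing }c\big\}.
\]
For $\delta\in\RR$, put $\|\alpha\|_\delta\equiv\|r^{-\delta}\alpha\|_{L^2(M)}$ and
\[
\cH^k_\delta(M)\equiv\{\alpha\in\Omega^k(M)\ |\ \|\alpha\|_\delta<\infty,\ d\alpha=0,\ d^*(r^{-2\delta}\alpha)=0\}.
\]
\end{definition}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for a two-sided bound. Our convention is $dd^c=2\sqrt{-1}\partial\bar\partial$.

\begin{definition}[Logarithmic growth]\label{d:log}
Let $M\subset\CC^N$ be a smooth connected affine variety of dimension $m\geq1$, and let $\fs\equiv1+\log(1+|z|^2)$. A K\"ahler form $\omega$ on $M$ has \emph{logarithmic growth of order} $\gamma>1$ if
\[
\omega=dd^c\Phi,\qquad \Phi\asymp\fs^\gamma,\qquad |d\Phi|^2_\omega\lesssim\Phi .
\]
We then put $r\equiv\Phi^{1/2}$.
\end{definition}

The condition does not depend on the embedding. It implies completeness, but it involves no bound on curvature or injectivity radius. The Tian--Yau metrics on complements of smooth anticanonical divisors in Fano manifolds are examples, with $\gamma=(m+1)/m$; see \cite{TY,HSVZ}. Let $W$ denote Deligne's weight filtration, and set
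\begin{equation}\label{e:w}
w(k,\ell)\equiv\gamma^{-1}\big((\gamma-1)(m-k)+\ell-k\big).
\end{equation}

\begin{theorem}\label{t:log}
Let $(M,\omega)$ have logarithmic growth of order $\gamma$.
\begin{enumerate}
\item If $c\in W_\ell H^k(M)\setminus W_{\ell-1}H^k(M)$, then $\cN(c,a)\asymp a^{w(k,\ell)}$ as $a\to\infty$.
\item If $\delta>0$, then $\alpha\mapsto[\alpha]$ is an isomorphism
\[
\cH^k_\delta(M)\cong W_\ell H^k(M),
\]
where $\ell$ is the largest integer with $w(k,\ell)<\delta$. If $\delta<0$, then
\[
\cH^k_\delta(M)\cong H^k_c(M)/W_\ell H^k_c(M),
\]
where $\ell$ is the largest integer with $w(k,\ell)\le\delta$.
\item Let $\delta>0$, and suppose that $\delta\ne w(k,\ell)$ for each weight $\ell$ occurring in $H^{k-1}(M)$. Then every exact $k$-form $\alpha$ with $\|\alpha\|_\delta<\infty$ has a primitive $\beta$ with $\|\beta\|_{\delta+1}\lesssim\|\alpha\|_\delta$.
\end{enumerate}
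\end{theorem}

Part (3) is the Fredholm property of the weighted de Rham complex. The proof of the theorem occupies Sections \ref{s:model}--\ref{s:manifold}.

Our second class of metrics is suggested by the elliptic fibration of an ALG or ALG$^*$ space.

\begin{definition}[Polynomial growth]\label{d:poly}
Let $M$ be a smooth connected variety with a proper non-constant morphism $f:M\to\CC^N$. Suppose that $M$ is Zariski open in a projective orbifold $X$, and that $f$ extends to $F:X\to\PP^N$. A K\"ahler form $\omega$ on $M$ has \emph{polynomial growth} if there are a K\"ahler form $\kappa$ on $X$ and smooth functions $\Phi,r>0$ on $M$ such that
\[
\omega=\kappa+dd^c\Phi,\qquad\Phi\asymp r^2,\qquad|dr|_\omega\lesssim1,
\]
and $\log r/\log|f|$ has a finite positive limit at infinity.
\end{definition}

The last condition leaves room for the logarithm of ALG$^*$ geometry, where $r^2\asymp|f|\log|f|$. The perverse filtration $P_jH^k(M)$ is the image of $H^k(\CC^N,{}^p\tau_{\le j}Rf_*\RR)$ in $H^k(M)$. Finite maps are $t$-exact, so all proper maps from $M$ to affine varieties give the same filtration.

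\begin{theorem}\label{t:poly}
Let $(M,\omega)$ have polynomial growth, and assume that $H^k(X)\to H^k(M)$ is onto. If $c\in P_jH^k(M)\setminus P_{j-1}H^k(M)$, then $\cN(c,a)=a^{j-k+o(1)}$ as $a\to\infty$.
\end{theorem}

We next turn to Higgs bundles. Let $\Sigma$ be a compact Riemann surface, or the quotient orbifold of one by a finite group. Let $M_B$ be the variety of semisimple representations $\pi_1(\Sigma)\to GL_n(\CC)$. Let $M_{Dol}$ be the corresponding moduli space of Higgs bundles $(E,\theta)$, on which $\CC^*$ acts by scaling $\theta$. These two varieties are homeomorphic. On the irreducible locus, their complex structures belong to Hitchin's hyperk\"ahler $L^2$ metric \cite{Hit,Cor,Sim94,Sim11}.

\begin{definition}
A \emph{Hitchin space} is a smooth connected closed subvariety $M\subset M_B$ of dimension $m\ge1$, consisting of irreducible representations, whose image in $M_{Dol}$ is a closed $\CC^*$-invariant subvariety. We give $M$ the induced metric, and put $r^2\equiv1+\|\theta\|_{L^2}^2$.
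\end{definition}

Such an $M$ is hyperk\"ahler, so $m$ is even. Taking one cone point with scalar monodromy gives the usual $GL_n$ and $SL_n$ moduli spaces of degree coprime to $n$. Other choices of cone points give strongly parabolic moduli spaces with generic rational weights. Below, $W$ refers to the Betti structure and $P$ to the Hitchin map.

\begin{theorem}\label{t:hitchin}
A Hitchin space has logarithmic growth of order $2$ in the Betti structure, and polynomial growth in the Dolbeault structure. For $c\in H^k(M)$ and an integer $w\ge0$, the following are equivalent:
\begin{enumerate}
\item $\cN(c,a)=O(a^w)$;
\item $c$ has a representative in $\cH^k_\delta(M)$ for $w<\delta\le w+1$, which is then unique;
\item $c\in W_{2(k+w)-m}H^k(M)$;
\item $c\in P_{k+w}H^k(M)$.
\end{enumerate}
Moreover, Theorem \ref{t:log}(3) holds for every non-integer $\delta>0$.
\end{theorem}

The excluded weights are the integers, just as in the Fredholm theory of \cite{CVZ}. The first condition does not mention a complex structure, and this has the following consequence.

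\begin{corollary}\label{c:pw}
Every Hitchin space satisfies
\[
W_{2j}H^*(M)=W_{2j+1}H^*(M)=P_{j+m/2}H^*(M).
\]
The same holds for any smooth connected component, consisting of irreducible representations, of the $GL_n$ character variety of a projective manifold of any dimension.
\end{corollary}

The shift by $m/2$ gives the customary normalization of $P$. For the full moduli spaces over a curve, this is the $P=W$ conjecture of de Cataldo--Hausel--Migliorini \cite{dCHM}, and it is known. They proved it in rank two. The $GL_n$ case is due to Maulik--Shen \cite{MS} and Hausel--Mellit--Minets--Schiffmann \cite{HMMS}, and the preprints \cite{OAI,Su} treat $SL_n$ and reductive groups. In those cases, what is new here is the metric meaning of the two filtrations and the method of proof. We use neither tautological classes nor the curious hard Lefschetz theorem, which is why the argument passes to subvarieties. That $P=W$ should reflect geometry at infinity was proposed in \cite{KNPS}; see also \cite{Sza}.

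Weighted Hodge theorems were previously obtained from precise asymptotics, as in \cite{Zuc,Nair,HHM,DR}. For Hitchin's metric, a vanishing theorem for unweighted harmonic forms outside the middle degree is in \cite{Hit00}. The case $k=0$ of Theorem \ref{t:log}(1) concerns volume growth; compare \cite{CaoV} in rank two.

Our replacement for asymptotics is Proposition \ref{p:compare}. It says that, on a region of size $a$, changing the potential by $O(a^2)$ changes minimal norms and Poincar\'e constants by a bounded factor. The two metrics need not be uniformly equivalent. So we may exchange the given metric for a model which does not resemble it. Related first variation formulas for functions appear in \cite{AJK}, and eigenvalue bounds in terms of potentials on Riemann surfaces in \cite{Liu}. The use of bounded primitives together with the Lefschetz operator goes back to \cite{Gro}.

\begin{remark}
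We have not verified the growth hypotheses for Higgs bundles with irregular singularities, which are the higher-dimensional analogues of ALG$^*$ spaces. We also do not treat singular moduli spaces, or the weight $\delta=0$.
\end{remark}

\section{The model space}\label{s:model}

In Sections \ref{s:model}--\ref{s:manifold}, $M$ is affine, and implied constants never depend on the parameter $R\ge10$. We use locally square integrable forms, which also compute de Rham cohomology.

\subsection{The model metric}
Resolve a projective closure of $M$ by blow-ups at infinity. This gives a smooth projective $X$ such that $D\equiv X\setminus M=\bigcup D_i$ has simple normal crossings, and an ample divisor $\sum e_iD_i$ with all $e_i>0$. Let $s_i$ be the defining section of $D_i$. Choose Hermitian metrics so that $x_i\equiv-\log|s_i|^2\ge1$ and so that $\kappa\equiv dd^c\sum e_ix_i$ extends to a K\"ahler form on $X$. Each $dd^cx_i$ extends smoothly to $X$. The function $\sum e_ix_i$ is comparable to $\fs$, and from now on we use it as $\fs$. The \emph{model metric} $g_R$ is the metric associated to
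\[
\kappa+R^{-1}\sum_i dx_i\wedge d^cx_i .
\]

Fix a compatible system of tubular neighborhoods $\pi_i:T_i\to D_i$, as in \cite[\S5]{Cle} or \cite{TMZ}. This means the following. Each $T_i$ is identified with the unit disc bundle of the normal bundle, which carries a Hermitian metric and a unitary connection. The identification induces the identity on the normal bundle. For a set $J$ of indices, $T_J\equiv\bigcap_{i\in J}T_i$ is the fiber product of these disc bundles over $D_J\equiv\bigcap_{i\in J}D_i$, with projection $\pi_J$. On $T_i\cap T_j$, the disc bundle $T_j$ and its connection are pulled back from $D_i$ by $\pi_i$. We put $D_\emptyset=X$.

Let $v_i$ be the fiber coordinate on $T_i$ and $\Theta_i$ the angular connection form. Set $t_i\equiv-\log|v_i|$ on $T_i$ and $t_i\equiv0$ elsewhere. The set
\[
U_R\equiv\{t_i\le R\text{ for all }i\}
\]
is a compact manifold with corners and a deformation retract of $M$. We have $\fs\lesssim R$ on $U_R$, and $\fs\gtrsim R$ on $\partial U_R$ and outside $U_R$.

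\begin{lemma}\label{l:metric}
Let $V(t)\equiv e^{-2t}+R^{-1}$, and let $g_{R,i}$ be the model metric of $D_i\setminus\bigcup_{j\ne i}D_j$. On $T_i\setminus D$,
\[
g_R\asymp\pi_i^*g_{R,i}+V(t_i)(dt_i^2+\Theta_i^2).
\]
\end{lemma}

\begin{proof}
Let $z_j$ be a local holomorphic equation for $D_j$. Then $v_j=bz_j+O(|z_j|^2)$ with $b$ smooth and non-zero, so $d\log v_j-d\log z_j$ is bounded with respect to $\kappa$. Hence $g_R$ is uniformly equivalent to a fixed smooth metric on $X$ plus the terms $R^{-1}(dt_j^2+\Theta_j^2)$, each taken on $T_j$. For $j\ne i$ these terms are pulled back by $\pi_i$.
\end{proof}

Note that $\int_0^RV\,dt\asymp1$.

\subsection{Cylindrical forms}
A form is \emph{cylindrical in direction $i$} if it equals $\pi_i^*p+\Theta_i\wedge\pi_i^*p'$ on $\{t_i\ge2\}$. It is \emph{basic in direction $i$} if moreover $p'=0$. It is cylindrical, or basic, if this holds in every direction. Let $\cB(D_J)$ be the space of $L^2$ forms on $D_J$ which are basic in the directions outside $J$.

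Fix a smooth function $\chi$ with $\chi(t)=0$ for $t\le1$ and $\chi(t)=1$ for $t\ge2$. Put $\widehat\Theta_J\equiv\bigwedge_{i\in J}\chi(t_i)\Theta_i$. By downward induction on $J$, a cylindrical form has a unique expansion
\begin{equation}\label{e:expansion}
u=\sum_J\widehat\Theta_J\wedge\pi_J^*u_J,\qquad u_J\in\cB(D_J).
\end{equation}
Let $\cC\equiv\bigoplus_J\cB(D_J)$ be the resulting Hilbert complex. It does not depend on $R$. The forms $d(\chi(t_i)\Theta_i)$ are smooth and basic. So the differential of $\cC$ is the sum of $\pm d$ on each summand and a bounded operator which lowers $|J|$ by one. Define the subcomplexes $W_l\cC\equiv\bigoplus_{|J|\le l}\cB(D_J)$ and the quotients $Q_l\equiv\cC/W_{l-1}\cC$. Thus $Q_0=\cC$, and $Q_l=0$ for $l>m$.

\begin{lemma}\label{l:cyl}
The following properties hold.
\begin{enumerate}
\item $\|u\|^2_{L^2(U_R,g_R)}\asymp\sum_JR^{|J|}\|u_J\|^2$ for $u\in\cC$.
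\item $H^k(\cC)=H^k(M)$, and the image of $H^k(W_l\cC)$ is $W_{k+l}H^k(M)$.
\item Each $Q_l$ has finite-dimensional cohomology, and hence closed range.
\item If $du\in W_{l-1}\cC$, then $du=du'$ for some $u'\in W_l\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{l:metric}, the $J$-th term of \eqref{e:expansion} has squared norm comparable to $R^{|J|}\|u_J\|^2$. On the set where $t_i\ge2$ for all $i\in J$, the part of $u$ divisible by $\widehat\Theta_J$ is the sum of the terms indexed by sets containing $J$. So (1) follows by downward induction.

Let $\Pi:X\to X$ collapse the part $\{t_i\ge2\}$ of each normal disc to its center, and stretch the remaining annulus radially. To an open set $O\subset X$, assign the cylindrical forms on $\Pi^{-1}(O)\cap M$ which are locally in the domain of $d$. Basic functions provide partitions of unity, so this is a filtered complex of fine sheaves.

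Locally, $\cB(D_J)$ is a tensor product of the $L^2$ complex of a ball and of complexes on discs, whose forms are required to be constant functions on an inner disc. Each factor has cohomology $\RR$, in degree zero. Thus the $l$-th graded piece is a resolution of $\bigoplus_{|J|=l}\RR_{D_J}[-l]$, with generators $\widehat\Theta_J$. This proves (3).

These are also the cohomology sheaves of $R\iota_*\RR$, where $\iota:M\to X$ is the inclusion. So our complex represents $R\iota_*\RR$, and $W$ is equivalent to its canonical filtration. By \cite[\S\S3.1--3.2]{Del}, this filtration induces the weight filtration as in (2), and its spectral sequence degenerates at $E_2$. Statement (4) is a restatement of the degeneration.
\end{proof}

\section{Weighted analysis on the model space}\label{s:analysis}

Let $(U,g)$ be a compact Riemannian domain with Lipschitz boundary. Denote by $G(U,g)$ the least constant such that every exact $L^2$ form $\alpha$, of any degree, has a primitive with $\|\beta\|^2\le G(U,g)\|\alpha\|^2$. Denote by $\cN(c;U,g)$ the least norm of a closed form in the class $c$. Fix a norm on $H^k(M)$ and a splitting $c=\sum c_\ell$ of the weight filtration. The aim of this section is the following estimate.

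\begin{proposition}\label{p:model}
We have $G(U_R,g_R)\lesssim R$, and for $c\in H^k(M)$,
\[
\cN(c;U_R,g_R)^2\asymp\sum_\ell R^{\ell-k}|c_\ell|^2 .
\]
\end{proposition}

We first reduce to cylindrical forms.

\begin{lemma}\label{l:reduce}
Every closed $u\in L^2(U_R,g_R)$ can be written as $u=u^{\rm cyl}+d\beta$, where $u^{\rm cyl}$ is cylindrical, $\|u^{\rm cyl}\|\lesssim\|u\|$ and $\|\beta\|\lesssim R^{1/2}\|u\|$.
\end{lemma}

\begin{proof}
We treat one direction $i$ at a time, and drop the index. The operations below act only on the $i$-th disc variable, and $\Theta_i$ is pulled back by $\pi_j$ for $j\neq i$. They therefore preserve cylindricity in the other directions.

\noindent\textbf{Step 1.} Cut off the generator of the circle action by a function of $t$ which is $0$ for $t\le\frac12$ and $1$ for $t\ge1$. By Lemma \ref{l:metric}, this vector field has bounded length, and its flow is uniformly bi-Lipschitz for times in $[0,2\pi]$. Average $u$ over these times and apply Cartan's homotopy formula. We may then assume that $u$ is circle invariant on $\{t\ge1\}$.

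\noindent\textbf{Step 2.} On $\{t\ge1\}$, write
\[
u=u_0+\Theta\wedge u_1,\qquad u_0=p+dt\wedge q,\qquad u_1=p'+dt\wedge q',
\]
where $p,q,p',q'$ are forms on $D_i$ depending on $t$. Let $|\cdot|$ be the $L^2$ norm for $g_{R,i}$ on the corresponding domain of $D_i$. The squared norm of $u$ on $\{t\geq 1\}$ is comparable to
\begin{equation}\label{e:norm}
\int_1^R\big(V|p|^2+|q|^2+|p'|^2+V^{-1}|q'|^2\big)\,dt .
\end{equation}
For an interval $S\subset[1,R]$, define
\[
E_Su_0\equiv\frac1{|S|}\int_Sp(s)\,ds,\qquad(I_Su_0)(t)\equiv\frac1{|S|}\int_S\int_s^tq(s')\,ds'\,ds,
\]
and likewise for $u_1$. Then $dI_S+I_Sd=1-E_S$. Take $S=[1,2]$ and $S'=[R/2,R]$, and set
\begin{align*}
Ku&\equiv I_Su_0-\Theta\wedge I_{S'}u_1,\\
Eu&\equiv E_Su_0+\Theta\wedge E_{S'}u_1-d\Theta\wedge(I_S-I_{S'})u_1 .
\end{align*}
Since $du=(du_0+d\Theta\wedge u_1)-\Theta\wedge du_1$, a direct computation gives $dK+Kd=1-E$. The form $(I_S-I_{S'})u_1$ is independent of $t$, so $Eu$ is cylindrical. As $u$ is closed,
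\begin{equation}\label{e:reduced}
u-d(\chi Ku)=(1-\chi)u+\chi Eu-d\chi\wedge Ku .
\end{equation}
By \eqref{e:norm}, the Cauchy--Schwarz inequality and $\int V\lesssim1$,
\begin{gather*}
|I_Su_0|(t)\lesssim t^{1/2}\|u\|,\qquad|I_Su_1|+|I_{S'}u_1|\lesssim\|u\|,\\
|E_Su_0|\lesssim\|u\|,\qquad|E_{S'}u_1|\lesssim R^{-1/2}\|u\|.
\end{gather*}
The curvature $d\Theta$ is a fixed smooth form on $D_i$, so it is bounded for $g_{R,i}$. Using \eqref{e:norm} again, we get $\|\chi Ku\|\lesssim R^{1/2}\|u\|$, and the right side of \eqref{e:reduced} has norm $\lesssim\|u\|$. It is cylindrical in direction $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:model}]
By Lemma \ref{l:reduce}, it is enough to consider cylindrical forms. By Lemma \ref{l:cyl}(1), such a form $\alpha$ satisfies
\begin{equation}\label{e:Q}
\|\alpha\|^2\asymp\sum_{l=0}^mR^l|\alpha|^2_{Q_l}.
\end{equation}

A class in $W_{k+l}H^k(M)$ has a fixed representative in $W_l\cC$, whose norm is $O(R^{l/2})$. This gives the upper bound for $\cN$. Conversely, $H^k(M)/W_{k+l-1}$ injects into the finite-dimensional Hausdorff space $H^k(Q_l)$. So if $\alpha$ represents $c$, then $|c_{k+l}|\lesssim|\alpha|_{Q_l}$. This gives the lower bound.

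Now let $\alpha$ be exact with $\|\alpha\|=1$. It is exact in $\cC$ by Lemma \ref{l:cyl}(2). By Lemma \ref{l:cyl}(3), there are $\beta_l\in Q_l$ with $d\beta_l=\alpha$ in $Q_l$ and $|\beta_l|\lesssim R^{-l/2}$. The difference $\beta_l-\beta_{l+1}$ is closed in $Q_{l+1}$.

By Lemma \ref{l:cyl}(4), the image in $Q_{l+2}$ of any closed element of $Q_{l+1}$ lifts to a closed element of $\cC$. By the closed graph theorem, the lift can be chosen to depend boundedly on the element. We obtain closed $z_l\in\cC$, for $0\le l\le m$, with
\[
z_l=\beta_l-\beta_{l+1}\ \text{ in }Q_{l+2},\qquad|z_l|_{\cC}\lesssim R^{-l/2}.
\]
Then $\beta\equiv\beta_0-\sum_lz_l$ is a primitive of $\alpha$ with $|\beta|_\cC\lesssim1$. In $Q_j$ with $j\ge1$, the sum telescopes to
\[
\beta=\beta_{j-1}-\sum_{l\ge j-1}z_l .
\]
Hence $|\beta|_{Q_j}\lesssim R^{(1-j)/2}$, and \eqref{e:Q} gives $\|\beta\|^2\lesssim R$.
\end{proof}

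\section{Weighted analysis on K\"ahler manifolds}\label{s:manifold}

\subsection{Changing the potential}
In this subsection, $U$ is a compact Lipschitz domain in a complex manifold of dimension $m$. We are given K\"ahler forms $\omega_s=\omega_0+s\,dd^c\varphi$ near $U$, for $0\le s\le1$. The function $\varphi$ is supported in the interior of $U$, at distance at least $\tau$ from $\partial U$. This distance is the same for all $s$, because the metrics agree outside $\Supp\varphi$. We write $\|\cdot\|_{(s)}$ for the $L^2$ norm of $\omega_s$.

\begin{lemma}\label{l:variation}
Suppose that $u\in L^2(U)$ satisfies $\Delta u=\lambda u$ in the interior, where $\lambda\ge0$ and $\Delta$ is the Hodge Laplacian of $\omega_{s_0}$. Then, at $s=s_0$,
\[
\Big|\frac d{ds}\|u\|_{(s)}^2\Big|\le C_m\sup|\varphi|\,(\lambda+\tau^{-2})\|u\|^2_{(s_0)} .
\]
\end{lemma}

\begin{proof}
Let $L$ and $\Lambda$ be the Lefschetz operators of $\omega_{s_0}$. Diagonalizing $dd^c\varphi$ at a point shows that the derivative equals
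\begin{equation}\label{e:var}
\langle dd^c\varphi\wedge u,Lu\rangle-\langle dd^c\varphi\wedge\Lambda u,u\rangle .
\end{equation}
For any form $v$, the Leibniz rule gives
\[
dd^c\varphi\wedge v=dd^c(\varphi v)-d(\varphi\,d^cv)+d^c(\varphi\,dv)+\varphi\,dd^cv .
\]
Therefore
\begin{equation}\label{e:parts}
\langle dd^c\varphi\wedge v,v'\rangle=\int_U\varphi\Big[(v,d^{c*}d^*v')-(d^cv,d^*v')+(dv,d^{c*}v')+(dd^cv,v')\Big].
\end{equation}
No derivative of $\varphi$ remains.

If $\Delta v=\lambda v$ and $\eta$ is a cut-off function, integration by parts gives
\[
\|\eta\,dv\|^2+\|\eta\,d^*v\|^2\lesssim\lambda\|\eta v\|^2+\big\||d\eta|\,v\big\|^2 .
\]
The same holds for $d^c$ and $d^{c*}$, since $\Delta=d^cd^{c*}+d^{c*}d^c$. All of $d,d^*,d^c,d^{c*},L,\Lambda$ commute with $\Delta$. So we can apply this inequality twice, with nested cut-off functions of gradient $O(\tau^{-1})$. On $\Supp\varphi$, each first order operator then costs a factor $C(\lambda+\tau^{-2})^{1/2}$ in $L^2$. Insert this into \eqref{e:parts} and \eqref{e:var}.
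\end{proof}

\begin{proposition}\label{p:compare}
Suppose that $|\varphi|\le A\tau^2$. The following hold, with constants depending only on $m$ and $A$.
\begin{enumerate}
\item For every closed $\alpha\in L^2(U)$,
\[
\inf_\xi\|\alpha+d\xi\|_{(0)}\asymp\inf_\xi\|\alpha+d\xi\|_{(1)} .
\]
Here $\xi$ may range either over all smooth forms, or over those with compact support in the interior.
\item $G(U,\omega_0)+\tau^2\asymp G(U,\omega_1)+\tau^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), let $n(s)$ be the square of the infimum for $\omega_s$. It is a Lipschitz function of $s$. Let $s_0$ be a point of differentiability, and let $u$ be the minimizer for $s_0$ in the $L^2$ closure of $\{\alpha+d\xi\}$. Then $u$ is closed and co-closed in the interior. We have $n(s)\le\|u\|_{(s)}^2$, with equality at $s_0$, so the two derivatives agree there. Lemma \ref{l:variation} with $\lambda=0$ gives $|n'|\le C_mAn$. Now integrate.

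For (2), the number $\lambda(s)\equiv1/G(U,\omega_s)$ is the infimum of
\begin{equation}\label{e:rayleigh}
\|d\psi\|_{(s)}^2\big/\operatorname{dist}_{(s)}(\psi,\ker d)^2
\end{equation}
over non-closed $\psi$. It is Lipschitz in $s$. At a point $s_0$ of differentiability, choose a minimizer $\psi\perp\ker d$ of unit norm. One exists by the compactness theorem of \cite{Pic}. In the interior, $\psi$ and $d\psi$ are eigenforms with eigenvalue $\lambda=\lambda(s_0)$.

The denominator in \eqref{e:rayleigh} is $\|\psi\|_{(s)}^2+O(|s-s_0|^2)$. Comparing derivatives as before,
\[
\lambda'(s_0)=\frac d{ds}\|d\psi\|_{(s)}^2-\lambda\frac d{ds}\|\psi\|_{(s)}^2 .
\]
By Lemma \ref{l:variation}, $|\lambda'|\lesssim A\tau^2\lambda(\lambda+\tau^{-2})$. This says that $|G'|\lesssim A(G+\tau^2)$, and we integrate again.
\end{proof}

We will build potentials with the regularized maximum $\rmax(h,h')$ of \cite[I.5.18]{Dem}. It lies within $1$ of $\max(h,h')$, and equals it where $|h-h'|\ge1$. If $\kappa'$ is a closed $(1,1)$-form such that $\kappa'+dd^ch$ and $\kappa'+dd^ch'$ are K\"ahler, then so is $\kappa'+dd^c\rmax(h,h')$.

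\subsection{Estimates on large domains}
Let $\omega=dd^c\Phi$ have logarithmic growth of order $\gamma$. For $c\in H^k(M)$, put
\[
|c|_R^2\equiv\sum_\ell R^{\gamma w(k,\ell)}|c_\ell|^2 .
\]

\begin{proposition}\label{p:local}
There is $B>1$ such that the following hold for large $R$, with all norms taken with respect to $\omega$.
\begin{enumerate}
\item An exact form $\alpha$ on $U_{BR}$ has a primitive $\beta$ on $U_R$ with
\[
\|\beta\|_{L^2(U_R)}\lesssim R^{\gamma/2}\|\alpha\|_{L^2(U_{BR})}.
\]
\item A closed form $\alpha$ on $U_{BR}$ in the class $c$ satisfies $|c|_R\lesssim\|\alpha\|_{L^2(U_{BR})}$.
\item Every class $c$ has a closed representative on $U_R$ of norm $\lesssim|c|_R$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct a metric which is $\omega$ on an inner region, is the model on a middle shell, and is equivalent to $\omega$ farther out. Put $y\equiv\fs/R$ and $\Phi_R\equiv\Phi/R^\gamma$, so that $C_0^{-1}y^\gamma\le\Phi_R\le C_0y^\gamma$. Let
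\[
h\equiv y+\epsilon R^{-2}\sum_ix_i^2 .
\]
Then
\[
R\,dd^ch=\kappa+2\epsilon R^{-1}\sum_i\big(x_i\,dd^cx_i+dx_i\wedge d^cx_i\big).
\]
On any fixed range of $y$, if $\epsilon$ is small, then $y\le h\le2y$, the form $dd^ch$ defines a metric comparable to $R^{-1}g_R$, and $|dy|\lesssim1$ for this metric.

\noindent\textbf{Step 1.} We choose constants in the following order, independently of $R$.
\begin{itemize}
\item Choose $b$ and $y_1$ so that $U\equiv U_{bR}$ satisfies $\{y\le5\}\subset U\subset\{y<y_1\}$.
\item Choose $A$ with $2A-2\ge C_0y_1^\gamma+1$, and $y_2$ with $C_0^{-1}y_2^\gamma\ge C_0y_1^\gamma+1$.
\item Choose a smooth convex increasing function $q$ with $q(z)=z$ for $z\le C_0y_1^\gamma$, and $q(z)\ge4Ay_2+1$ for $z\ge C_0y_1^\gamma+1$.
\item Choose $\epsilon$ suitable for the range $y\le2y_2$.
\end{itemize}
Define $h_0\equiv Ah-2A-2$. Set $\Psi\equiv\rmax(q(\Phi_R),h_0)$ on $\{y\le2y_2\}$, and $\Psi\equiv q(\Phi_R)$ elsewhere. By our choices,
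\[
\Psi=\Phi_R\ \text{ on }\{y\le1\},\qquad\Psi=h_0\ \text{ on }\{4\le y\le y_1\},\qquad\Psi=q(\Phi_R)\ \text{ on }\{y\ge y_2\}.
\]
So $\omega'\equiv dd^c\Psi$ is K\"ahler. Since $|d\Phi|^2\lesssim\Phi$, on any fixed range of $\Phi_R$ the form $dd^cq(\Phi_R)$ is comparable to $R^{-\gamma}\omega$, and $\Phi_R$ has bounded gradient for it.

\noindent\textbf{Step 2.} On $U$, the function $\Psi-h_0$ is bounded and supported in $\{y\le4\}$. This set is at distance $\gtrsim1$ from $\partial U$. By Propositions \ref{p:compare} and \ref{p:model},
\begin{equation}\label{e:step2}
G(U,\omega')\lesssim1,\qquad\cN(c;U,\omega')^2\asymp R^{k-m}\sum_\ell R^{\ell-k}|c_\ell|^2=R^{-\gamma(m-k)}|c|_R^2 .
\end{equation}

\noindent\textbf{Step 3.} Choose regular values $z_0\in(\frac1{4C_0},\frac1{2C_0})$ and $z_1\in(C_0y_2^\gamma+1,C_0y_2^\gamma+2)$ of $\Phi_R$. The function $\Psi-q(\Phi_R)$ is bounded and supported in the shell $\{z_0\le\Phi_R\le z_1\}$, at distance $\gtrsim1$ from its boundary. Apply Proposition \ref{p:compare}(1) on this shell, with compactly supported $\xi$. For every closed $\alpha$ on $\{\Phi_R\le z_1\}$, we obtain $\tilde\alpha=\alpha+d\xi$ such that
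\begin{equation}\label{e:step3}
\tilde\alpha=\alpha\ \text{ on }\{\Phi_R\le z_0\},\qquad\|\tilde\alpha\|_{\omega'}\lesssim\|\alpha\|_{R^{-\gamma}\omega}.
\end{equation}

We have $\{\Phi_R\le z_0\}\subset U\subset\{\Phi_R\le z_1\}$, and $\omega'=R^{-\gamma}\omega$ on the first set. To prove (1) and (2), apply \eqref{e:step2} to $\tilde\alpha$. To prove (3), restrict a minimizer for $\cN(c;U,\omega')$ to the first set. Multiplying a metric by $R^\gamma$ multiplies squared norms of $k$-forms by $R^{\gamma(m-k)}$. Finally, the inner set contains $U_{R/B'}$ and the outer set lies in $U_{B'R}$, for a fixed $B'$. Renaming $R$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:log}}
Part (1) follows from Proposition \ref{p:local}(2) and (3), because $r\asymp\fs^{\gamma/2}$.

Put $R_j\equiv B^jR_0$, $V_j\equiv U_{R_j}$ and $r_j\equiv R_j^{\gamma/2}$. After enlarging $B$, there are functions $\eta_j$ of $r$ which equal $1$ near $V_{j-1}$, are supported in the interior of $V_j$, and satisfy $|d\eta_j|\lesssim r_j^{-1}$. For $\delta>0$,
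\begin{equation}\label{e:dyadic}
\|u\|_\delta^2\asymp\sum_jr_j^{-2\delta}\|u\|^2_{L^2(V_j)} .
\end{equation}

We will use the following gluing procedure twice. Suppose that $u_j\in L^2(V_j)$ satisfy $du_j=\alpha$, and that $u_{j+1}-u_j$ is exact on $V_j$. By Proposition \ref{p:local}(1), write $u_{j+1}-u_j=d\xi_j$ on $V_{j-1}$. Define $u\equiv u_2$ on $V_0$, and
\[
u\equiv u_j+d\big((1-\eta_{j-1})\xi_j\big)\quad\text{on }V_{j-1}\setminus V_{j-2},\qquad j\ge2 .
\]
The pieces match, $du=\alpha$ on $M$, and
\begin{equation}\label{e:glue}
\|u\|_{L^2(V_{j-1}\setminus V_{j-2})}\lesssim\|u_j\|_{L^2(V_j)}+\|u_{j+1}\|_{L^2(V_{j+1})} .
\end{equation}

We now prove (2) for $\delta>0$. If $\alpha$ is closed and $\|\alpha\|_\delta<\infty$, then $\cN([\alpha],a)=o(a^\delta)$. So $[\alpha]\in W_\ell$ by part (1).

Conversely, let $c\in W_\ell$. Glue the representatives given by Proposition \ref{p:local}(3). By \eqref{e:glue}, the result is a representative with $\|\alpha\|_\delta<\infty$. Subtract its orthogonal projection, for $\|\cdot\|_\delta$, onto the closure of $dC_c^\infty$. That closure consists of exact forms, so we obtain an element of $\cH^k_\delta$ in the class $c$.

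Suppose next that $\alpha\in\cH^k_\delta$ is exact. Let $\beta_j$ be its primitive on $V_j$ from Proposition \ref{p:local}(1). The form $d(\eta_j\beta_j)$ is orthogonal to $r^{-2\delta}\alpha$. Hence
\[
\int_M\eta_j|\alpha|^2r^{-2\delta}=-\int_M(d\eta_j\wedge\beta_j,\alpha)\,r^{-2\delta}\lesssim r_j^{-2\delta}\|\alpha\|^2_{L^2(V_{j+1})} .
\]
The right side tends to zero by \eqref{e:dyadic}, so $\alpha=0$.

For $\delta<0$, the map $\alpha\mapsto r^{-2\delta}*\alpha$ identifies $\cH^k_\delta$ with the dual of $\cH^{2m-k}_{-\delta}$, through the wedge pairing. Under Poincar\'e duality, the annihilator of $W_{\ell'}H^{2m-k}$ is $W_{2m-\ell'-1}H^k_c$. Since $w(2m-k,2m-\ell)=-w(k,\ell)$, the stated formula follows.

For (3), take primitives $\beta_j$ on $V_j$ as above. Let $c^j\in H^{k-1}(M)$ be the class of $\beta_{j+1}-\beta_j$. By Proposition \ref{p:local} and \eqref{e:dyadic},
\[
\sum_jr_j^{-2\delta-2}\big(\|\beta_j\|^2+|c^j|^2_{R_j}\big)\lesssim\|\alpha\|_\delta^2 .
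\]
We have $w(k-1,\ell)=w(k,\ell)+1$, and this differs from $\delta+1$ for every weight that occurs. Define $b^j\in H^{k-1}(M)$ by
\[
b^j_\ell\equiv\sum_{i<j}c^i_\ell\quad\text{if }w(k-1,\ell)<\delta+1,\qquad b^j_\ell\equiv-\sum_{i\ge j}c^i_\ell\quad\text{otherwise.}
\]
Then $b^{j+1}-b^j=c^j$. The $r_j$ form a geometric sequence, so Young's inequality for convolutions gives
\[
\sum_jr_j^{-2\delta-2}|b^j|^2_{R_j}\lesssim\|\alpha\|_\delta^2 .
\]
Subtract from $\beta_j$ a representative of $b^j$ given by Proposition \ref{p:local}(3). Consecutive primitives now differ by exact forms. Gluing them and using \eqref{e:glue} gives the required $\beta$. \qed

\section{Applications}

\subsection{The perverse filtration}

\begin{proof}[Proof of Theorem \ref{t:poly}]
Put $w\equiv j-k$. By Artin vanishing, $w\ge0$. Since $f$ is proper, $M=F^{-1}(\CC^N)$. Let $u\equiv\log(1+|f|^2)$. Then $\sigma\equiv dd^cu$ extends to $X$ as the pull-back of the Fubini--Study form.

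\noindent\textbf{Step 1: the lower bound.} By \cite[Theorem 4.1.1]{dCM}, $P_{k+w-1}H^k(M)$ is the kernel of restriction to the preimage $S$ of a general affine subspace of codimension $w$. Thus $c|_S\ne0$. Write $S=\{g=0\}$, where $g:M\to\CC^w$ is an affine function of $f$ and is a submersion along $S$.

Choose a closed compactly supported form $\zeta_0$ on $S$ with $\int_Sc\wedge\zeta_0\ne0$. Trivialize $g$ near $\Supp\zeta_0$. Put $\zeta\equiv\zeta_0\wedge g^*\nu$, where $\nu$ is a top degree form on $\CC^w$ of integral one, supported near $0$. Then $\zeta$ is closed, has compact support, and $\int_Mc\wedge\zeta\ne0$. For $b\ge1$, the metric $\kappa+b\,dd^c\log(1+|g|^2)$ is comparable to $\kappa+b|dg|^2$ on $\Supp\zeta$. For this metric we therefore have
\begin{equation}\label{e:zeta}
\|\zeta\|^2\lesssim b^{-w}.
\end{equation}

Fix $C_1$ such that $\{\Phi\le3a^2\}\subset\{r\le C_1a/2\}$ for all $a$. Let $U$ be a regular sublevel set of $r$, at a level between $C_1a$ and $2C_1a$. On $U$ we have $\log(1+|g|^2)\le C_2\log a$. Set
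\[
b\equiv\frac{a^2}{C_2\log a},\qquad h\equiv a^2+b\log(1+|g|^2),\qquad\Psi\equiv\rmax(\Phi,h).
\]
For large $a$, we have $\Psi=h$ near $\Supp\zeta$. Also $\Psi-\Phi=O(a^2)$, and it is supported in $\{\Phi\le3a^2\}$, at distance $\gtrsim a$ from $\partial U$. Pairing a representative of $c$ with $\zeta$, and using Proposition \ref{p:compare}(1) and \eqref{e:zeta}, we get
\[
\cN(c,2C_1a)\gtrsim\cN(c;U,\kappa+dd^c\Psi)\gtrsim b^{w/2}=a^{w+o(1)} .
\]

\noindent\textbf{Step 2: choosing a lift to $X$.} The space $X$ is a rational homology manifold. By the decomposition theorem \cite[\S6.2]{BBD}, $RF_*\RR\cong\bigoplus_i\cP_i[-i]$. Each $\cP_i$ is perverse and satisfies the hard Lefschetz theorem for the hyperplane class. Restriction to $M$ respects this decomposition, and is onto. So $c$ is the restriction of a sum of classes $v\in H^{-w'}(\PP^N,\cP_{k+w'})$ with $0\le w'\le w$. The class of $\sigma$ vanishes on $M$, so we may take each $v$ to be primitive: $\sigma^{w'+1}v=0$.

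Let $Z\subset\PP^N$ be a general linear subspace of codimension $w'+1$. The restriction of $v$ to $Z$ lies in $H^1$ of the perverse sheaf $\cP_{k+w'}|_Z[-w'-1]$. In positive degrees the Gysin map of a general hyperplane is injective, by Artin vanishing on its complement. The iterated Gysin image of $v|_Z$ is a multiple of $\sigma^{w'+1}v=0$. Hence $v$ vanishes on $F^{-1}(Z)$. So it has a smooth representative $\alpha$ on $X$ which vanishes over a neighborhood $O$ of $Z$.

Let $z$ be homogeneous coordinates, and let $z'$ be the $w'+1$ linear forms defining $Z$. For large $C$, the form
\[
\sigma'\equiv F^*dd^c\rmax\big(\log|z'|^2,\log|z|^2-C\big)
\]
is semipositive and cohomologous to $\sigma$. It has rank at most $w'$ outside $F^{-1}(O)$. (If $Z$ is empty, take $\sigma'=\sigma$.) On $\Supp\alpha$, the volume form of $\kappa+b\sigma'$ is thus $O(b^{w'})$, while $|\alpha|$ stays bounded. Therefore
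\begin{equation}\label{e:hodge}
\|\alpha\|^2_{\kappa+b\sigma'}\lesssim b^{w'}\le b^w .
\end{equation}

\noindent\textbf{Step 3: the upper bound.} Fix $\epsilon>0$. Let $u_0$ be the maximum of $u$ on $\{r\le a\}$, and put $b\equiv a^{2+\epsilon}$. For large $a$, the last condition of Definition \ref{d:poly} gives $\Phi+1\le b$ on $\{u\le u_0+3\}$. Let $h\equiv b(u-u_0-1)$. Set $\Psi\equiv\rmax(\Phi,h)$ on $\{u\le u_0+3\}$, and $\Psi\equiv h$ elsewhere. Then $\kappa+dd^c\Psi$ is a K\"ahler form on $X$, cohomologous to $\kappa+b\sigma$, and equal to $\omega$ on $\{r\le a\}$.

By the Hodge--Riemann relations, which hold on K\"ahler orbifolds, the norm of a harmonic representative depends only on the K\"ahler class. So by \eqref{e:hodge}, the harmonic representative of $v$ for $\kappa+dd^c\Psi$ has squared norm $\lesssim b^w$. Restricting to $M$ and summing over $v$ gives $\cN(c,a)\lesssim a^{(1+\epsilon/2)w}$.
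\end{proof}

\subsection{Hitchin spaces}
Let $M$ be a Hitchin space. In the Dolbeault structure it is a closed smooth subvariety, and the Hitchin map is proper on it \cite{Sim94}. Replace the components of this map by suitable powers. We obtain a proper map $f:M\to\CC^N$ which is homogeneous of a single degree $e$ for the $\CC^*$-action.

We recall two facts from \cite{Hit}. The circle $S^1\subset\CC^*$ acts by isometries, and its moment map $\mu$ for the Dolbeault structure is a positive multiple of $\|\theta\|^2$. A positive multiple of $\mu$ is also a K\"ahler potential for the Betti structure. Both facts persist on $M$. Tangent vectors are pairs $(\dot A,\dot\theta)$ with the $L^2$ norm, so $|d\mu|^2\lesssim\mu$, and hence $|dr|\lesssim1$. In Appendix \ref{s:app} we check that
\begin{equation}\label{e:sizes}
r\asymp1+|f|^{1/e}\qquad\text{and}\qquad r\asymp\fs .
\end{equation}
The second estimate shows that the Betti structure has logarithmic growth of order $2$.

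\begin{lemma}\label{l:cut}
The Dolbeault structure has polynomial growth, for a compactification $X$ such that $H^*(X)\to H^*(M)$ is onto.
\end{lemma}

\begin{proof}
We use the symplectic cut, as in \cite{Hau}. Let $\CC^*$ act diagonally on
\[
Y\equiv(M\times\CC)\setminus(f^{-1}(0)\times\{0\}),
\]
with coordinate $z$ on the second factor. The quotient $X\equiv Y/\CC^*$ is a projective orbifold containing $M=\{z\ne0\}/\CC^*$. The map $f$ extends as $[z^e:f]$. The $\CC^*$-action contracts $M$ towards the projective variety $f^{-1}(0)$, so $H^*(M)$ is pure and the restriction map is onto; see \cite{HRV}.

Let $\psi_t$ be the action of $e^t$, with generator $\xi$. Give $Y$ the product K\"ahler form $\omega_Y$. Its moment map $\mu_Y=\mu+|z|^2/2$ is normalized by $\iota_\xi\omega_Y=d^c\mu_Y$. Fix a level $\mu_0>1+\sup_{|f|\le1}\mu$. The function $\mu_Y$ increases strictly along each orbit of $\psi_t$. So for $p\in Y$ there is a unique $t(p)$ with $\mu_Y(\psi_{t(p)}p)=\mu_0$. Let $\kappa$ be the K\"ahler quotient form on $X$ at this level. By the homotopy formula, its pull-back to $Y$ is
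\[
\omega_Y+d\int_0^{t(p)}\psi_s^*d^c\mu_Y\,ds=\omega_Y+dd^c\int_0^{t(p)}(\mu_Y\circ\psi_s-\mu_0)\,ds .
\]
Restricting to $z=1$ gives $\omega=\kappa+dd^c\Phi$, with
\[
\Phi(x)=C+\int_{t(x,1)}^0\big(\mu(\psi_sx)+\tfrac12e^{2s}-\mu_0\big)\,ds .
\]
Write $\varrho\equiv|f(x)|^{1/e}$, and suppose that it is large. Then $-\log\varrho\le t(x,1)\le-1$, and the integrand is non-negative. By \eqref{e:sizes}, the integrand is $O(1+\exp(2s)\varrho^2)$, and it is $\gtrsim\varrho^2$ for $-1\le s\le0$. So $\Phi\asymp r^2$ when $C$ is large. Finally, $\log r/\log|f|\to1/e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hitchin}]
The growth conditions have just been verified, with the same function $r$ up to a constant factor. Let $c\in H^k(M)$ be non-zero. Let $\ell$ and $j$ be minimal with $c\in W_\ell$ and $c\in P_j$. Theorems \ref{t:log} and \ref{t:poly} compute the same limit:
\begin{equation}\label{e:pw}
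\frac{m-2k+\ell}2=\lim_{a\to\infty}\frac{\log\cN(c,a)}{\log a}=j-k .
\end{equation}
In particular, $w(k,\ell)$ is an integer for every weight $\ell$ that occurs, in any degree. All the assertions now follow from Theorem \ref{t:log}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:pw}]
By \eqref{e:pw}, $\ell=2j-m$ for every non-zero class, which is the first statement.

Let $M$ be a component as in the second statement, for a projective manifold $Y$. We may assume that $\dim M>0$. Choose a smooth complete intersection curve $\Sigma\subset Y$. Then $\pi_1(\Sigma)\to\pi_1(Y)$ is onto, so restriction embeds $M$ as a closed subvariety of $M_B$ consisting of irreducible representations.

Restriction of Higgs bundles is algebraic, $\CC^*$-equivariant, and compatible with the non-abelian Hodge homeomorphism \cite{Sim94}. So the image of $M$ is a Hitchin space. The Hitchin maps of $Y$ and of $\Sigma$ are both proper on $M$, and hence define the same perverse filtration.
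\end{proof}

\appendix
\section{Estimates for Higgs bundles}\label{s:app}

We prove \eqref{e:sizes}. The arguments are standard; compare \cite{Hit,Cor,Sim94}. In the orbifold case we work equivariantly on a smooth finite cover.

\subsection{The Hitchin map}
Let $f_j\equiv\tr\Lambda^j\theta\in H^0(K_\Sigma^j)$, and put $\varrho\equiv\max_j\|f_j\|^{1/j}$. This is comparable to $|f|^{1/e}$. Pointwise, $|f_j|^{2/j}\lesssim|\theta|^2$. On the finite-dimensional space $H^0(K_\Sigma^j)$, the function $(\int|f_j|^{2/j})^{j/2}$ is comparable to any norm. So $\varrho\lesssim\|\theta\|_{L^2}$.

Conversely, the Bochner formula and Hitchin's equation give
\[
-\Delta|\theta|^2\ge C^{-1}|[\theta,\theta^*]|^2-C|\theta|^2,
\]
where $\Delta$ is the non-negative Laplacian. At a maximum of $|\theta|$ we thus have $|[\theta,\theta^*]|\lesssim|\theta|$. A normal nilpotent matrix is zero, so homogeneity and compactness give
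\[
|\theta|^2\lesssim|[\theta,\theta^*]|+\max_j|f_j|^{2/j}.
\]
Hence $\sup|\theta|\lesssim1+\varrho$.

\subsection{The Betti coordinates}
The coordinate ring of $M$ is generated by the traces of the holonomy along finitely many loops. The flat connection is a unitary connection plus $\theta+\theta^*$. So along any loop,
\[
\log|\tr\mathrm{Hol}|\le\log n+C\int|\theta| .
\]
Average this over a fixed family of freely homotopic loops which sweep out an immersed annulus. This gives $\fs\lesssim1+\|\theta\|_{L^2}$.

For the converse, let $\rho$ be the representation. Let $v$ be the tuple of its values on a finite symmetric generating set of $\pi_1(\Sigma)$. The conjugation orbit of $v$ is closed, so we may assume that $v$ has minimal norm in it. By the Kempf--Ness theorem, the minimal vectors form a closed cone, on which the homogeneous generators $I$ of the invariant ring vanish simultaneously only at $0$. Thus $|v|\lesssim\max_I|I(v)|^{1/\deg I}$. The $I$ are regular functions on $M$, so $\log|v|\lesssim\fs$. Consequently each generator moves the base point $o\in GL_n(\CC)/U(n)$ by a distance $\lesssim\fs$.

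Fix a smooth compactly supported function $\eta\ge0$ on the universal cover of $\Sigma$ whose translates sum to one. Send a point $x$ to the barycenter of the points $\rho(g)o$, taken with masses $\eta(g^{-1}x)$. In non-positive curvature the barycenter is $1$-Lipschitz for the transport distance. So this equivariant map has Lipschitz constant $\lesssim\fs$. The harmonic metric minimizes energy among equivariant maps, and its energy is a multiple of $\|\theta\|_{L^2}^2$. Hence $\|\theta\|_{L^2}\lesssim\fs$.

\begin{thebibliography}{HMMS22}

\bibitem[AJK15]{AJK} V. Apostolov, D. Jakobson, and G. Kokarev, \emph{An extremal eigenvalue problem in K\"ahler geometry}, J. Geom. Phys. \textbf{91} (2015).

\bibitem[BBD82]{BBD} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[Cao26a]{CaoV} S. Cao, \emph{On the asymptotics of the volume of Hitchin moduli spaces}, arXiv:2609.09795.

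\bibitem[Cao26b]{CaoM} S. Cao, \emph{Periods, isomonodromy, and modularity of ALG/ALG$^*$ gravitational instantons}, arXiv:2611.25623.

\bibitem[CK02]{CK} S. Cherkis and A. Kapustin, \emph{Hyper-K\"ahler metrics from periodic monopoles}, Phys. Rev. D \textbf{65} (2002), 084015.

\bibitem[Cle77]{Cle} C. H. Clemens, \emph{Degeneration of K\"ahler manifolds}, Duke Math. J. \textbf{44} (1977).

\bibitem[Cor88]{Cor} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988).

\bibitem[CVZ23]{CVZ} G. Chen, J. Viaclovsky, and R. Zhang, \emph{Hodge theory on ALG$^*$ manifolds}, J. Reine Angew. Math. \textbf{799} (2023).

\bibitem[dCHM12]{dCHM} M. de Cataldo, T. Hausel, and L. Migliorini, \emph{Topology of Hitchin systems and Hodge theory of character varieties: the case $A_1$}, Ann. of Math. \textbf{175} (2012).

\bibitem[dCM10]{dCM} M. de Cataldo and L. Migliorini, \emph{The perverse filtration and the Lefschetz hyperplane theorem}, Ann. of Math. \textbf{171} (2010).

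\bibitem[Del71]{Del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem[Dem12]{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[DR24]{DR} P. Dimakis and F. Rochon, \emph{Asymptotic geometry at infinity of quiver varieties}, arXiv:2410.15424.

\bibitem[Gro91]{Gro} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991).

\bibitem[Hau98]{Hau} T. Hausel, \emph{Compactification of moduli of Higgs bundles}, J. Reine Angew. Math. \textbf{503} (1998).

\bibitem[HHM04]{HHM} T. Hausel, E. Hunsicker, and R. Mazzeo, \emph{Hodge cohomology of gravitational instantons}, Duke Math. J. \textbf{122} (2004).

\bibitem[Hit87]{Hit} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. \textbf{55} (1987).

\bibitem[Hit00]{Hit00} N. Hitchin, \emph{$L^2$-cohomology of hyperk\"ahler quotients}, Comm. Math. Phys. \textbf{211} (2000).

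\bibitem[HMMS22]{HMMS} T. Hausel, A. Mellit, A. Minets, and O. Schiffmann, \emph{$P=W$ via $\mathcal H_2$}, arXiv:2209.05429.

\bibitem[HRV15]{HRV} T. Hausel and F. Rodriguez Villegas, \emph{Cohomology of large semiprojective hyperk\"ahler varieties}, Ast\'erisque \textbf{370} (2015).

\bibitem[HSVZ22]{HSVZ} H.-J. Hein, S. Sun, J. Viaclovsky, and R. Zhang, \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[KNPS15]{KNPS} L. Katzarkov, A. Noll, P. Pandit, and C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. \textbf{336} (2015).

\bibitem[Liu26]{Liu} H. Liu, \emph{Spectral estimates for compact Riemann surfaces via K\"ahler potentials}, arXiv:2609.14333.

\bibitem[MS24]{MS} D. Maulik and J. Shen, \emph{The $P=W$ conjecture for $GL_n$}, Ann. of Math. \textbf{200} (2024).

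\bibitem[MSWW19]{MSWW} R. Mazzeo, J. Swoboda, H. Weiss, and F. Witt, \emph{Asymptotic geometry of the Hitchin metric}, Comm. Math. Phys. \textbf{367} (2019).

\bibitem[Nai99]{Nair} A. Nair, \emph{Weighted cohomology of arithmetic groups}, Ann. of Math. \textbf{150} (1999).

\bibitem[Ope26]{OAI} OpenAI, \emph{$P=W$ in composite rank for fixed determinant}, preprint, github.com/openai/math, 2026.

\bibitem[Pic84]{Pic} R. Picard, \emph{An elementary proof for a compact imbedding result in generalized electromagnetic theory}, Math. Z. \textbf{187} (1984).

\bibitem[Sim94]{Sim94} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I, II}, Publ. Math. IH\'ES \textbf{79}, \textbf{80} (1994).

\bibitem[Sim11]{Sim11} C. Simpson, \emph{Local systems on proper algebraic $V$-manifolds}, Pure Appl. Math. Q. \textbf{7} (2011).

\bibitem[Su26]{Su} T. Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.

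\bibitem[Sza21]{Sza} S. Szab\'o, \emph{Perversity equals weight for Painlev\'e spaces}, Adv. Math. \textbf{383} (2021).

\bibitem[TMZ18]{TMZ} M. Farajzadeh Tehrani, M. McLean, and A. Zinger, \emph{Normal crossings singularities for symplectic topology}, Adv. Math. \textbf{339} (2018).

\bibitem[TY90]{TY} G. Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature I}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[Zuc79]{Zuc} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109} (1979).

\end{thebibliography}

\end{document}
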